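\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{example}[theorem]{Example}
\newcommand{\oc}[1]{\langle #1\rangle}
\newcommand{\St}{\mathcal S}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{The Nisan--Ronen Lower Bound with $2n-1$ Jobs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nisan and Ronen conjectured that no deterministic truthful mechanism for $n$ unrelated machines approximates the makespan within a factor smaller than $n$. Dobzinski and Shaulker proved a lower bound of $3-\delta$ with $7(n-1)/3$ jobs. Christodoulou, Koutsoupias, and Kov\'acs later proved the conjecture, using a very large number of jobs. We show that $2n-1$ jobs suffice: with $m$ jobs, every truthful mechanism has ratio at least $\min\{n,(m+1)/2\}$. This determines the optimal ratio exactly for $m\ge 2n-1$, and within a factor of $2$ for all $m$ and $n$.

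For three machines we obtain a lower bound of $2.5$ with three jobs and the tight bound of $3$ with five jobs. We also show that $n$ jobs do not suffice for the bound $n$, by giving a deterministic truthful mechanism that beats VCG when $m$ is close to $n$.
\end{abstract}

\section{Introduction}

A set of $m$ jobs has to be divided among $n$ unrelated machines. Machine $i$ is a selfish player, and only it knows the time $t_i^j$ that it needs for job $j$. We look for a deterministic truthful mechanism whose makespan is close to the optimum. Write $\rho(n,m)$ for the infimum of the approximation ratios of such mechanisms.

Nisan and Ronen \cite{NR} observed that the VCG mechanism gives $\rho(n,m)\le\min\{n,m\}$. They proved a lower bound of $2$ and conjectured that the answer is $n$. The lower bound was raised to $1+\sqrt2$ \cite{CKV07}, to $2.618$ \cite{KV}, and to $2.755$ \cite{GHP}. Dobzinski and Shaulker \cite{DS20} then showed that for every $\delta>0$ there is an $n$ with $\rho(n,7(n-1)/3)\ge3-\delta$. Christodoulou, Koutsoupias, and Kov\'acs obtained $1+\sqrt{n-1}$ \cite{CKK21} and finally settled the conjecture \cite{CKK23} by proving $\sup_m\rho(n,m)=n$. Very recently, three papers \cite{ACKKS,Li,WXZ} proved a lower bound of $(n+1)/2$ for randomized mechanisms.

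The linear bounds let the number of jobs be as large as the proof requires. The instance of \cite{CKK23} is a complete multigraph of very high multiplicity, and the randomized bounds pass to a limit in the number of added jobs. To our knowledge, no bound linear in $n$ was known with polynomially many jobs.

\emph{Our main result is that $\rho(n,m)\ge\min\{n,(m+1)/2\}$ for all $n$ and $m$. In particular, $\rho(n,m)=n$ whenever $m\ge 2n-1$.} Since $7(n-1)/3\ge 2n-1$ for $n\ge4$, the bound $3-\delta$ of \cite{DS20} becomes the optimal bound $n$, with the same numbers of machines and jobs. The proof is in Section~\ref{sec:main}. It does not use the earlier lower bounds, and it assumes no continuity or measurability of the mechanism.

Section~\ref{sec:small} treats small instances. We show that $\rho(n,m)\ge m/2+1$ for $2\le m\le n$. Together with the main result, this improves the bounds of \cite{DS20,CKV07} for three machines and three, four, or five jobs.

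One might now expect that $\rho(n,m)=\min\{n,m\}$ always holds. Section~\ref{sec:upper} disproves this: if $24$ divides $n$, then $\rho(n,n)\le(1-\frac1{2424})n$. We do not determine the exact value of $\rho(n,m)$ for general $m<2n-1$. In that range a gap of a factor less than $2$ remains.

\subsection{A High-Level View of Previous Lower Bounds}

The final instance in \cite{CKK23} is a \emph{star}. One player, the root, competes for each job against a single other player, a leaf. The root also has a \emph{dummy} job that nobody else can perform, a device from \cite{CKV07}. If the root receives all the jobs, and the optimum spreads them evenly over all the players, then the ratio is $n$.

Such an instance is much easier to find if the root is paid separately for each job. Indeed, Nisan and Ronen \cite{NR} proved their conjecture for mechanisms with additive payments. For two players, a finite ratio forces additivity \cite{DS08,CKV08}. For more players it does not, if the mechanism has to work only on one fixed star: there a non-additive mechanism achieves ratio $2$ \cite{CKKgraphs}. The proof in \cite{CKK23} therefore searches among many parallel jobs for a star on which the root is treated almost additively.

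We show that no search is needed. If a mechanism has a finite ratio on all instances, then its payments are additive on every star (Proposition~\ref{prop:add}). To prove this we use instances in which three players compete for the same job.

\subsection{Warm-Up: Three Machines and Five Jobs}

Take additivity for granted, and ignore ties. Draw $s,s'$ independently and uniformly from $[0,1]$, order the players at random, and consider
\[
\begin{pmatrix}
\theta_1&\theta_2&\theta_3&\theta_4&1\\
s&1-s&\infty&\infty&\infty\\
\infty&\infty&s'&1-s'&\infty
\end{pmatrix},
\]
where $\theta_j$ is the largest cost at which the root still gets job $j$. The optimal makespan is $1$.

Fix the last row. By additivity, the winner of job $1$ depends only on the two finite costs in its column, whichever of the first two players is the root. Every point of the unit square is won by one of these two players, so $\E[\theta_1]\ge1/2$. The same holds for the other three jobs, and the expected load of the root is at least $3$.

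Exchanging a root with a leaf, and comparing areas in a square, are ideas from \cite{CKK10,LY,CKK23}. What we add here is the pairing of $s$ with $1-s$. It makes every cost uniform while keeping every leaf fully loaded.

\subsection{The General Lower Bound}

An induction on the number of jobs reduces additivity to the case of three players $0,1,2$ and two jobs $a,b$. A failure of additivity is then a \emph{switch}: a contest for $a$ between two players whose result changes when $b$ moves to the third player.

Switches do occur in truthful mechanisms, for instance in the affine minimizer of Example~\ref{ex:cyclic}. That mechanism has an infinite ratio, because its additive constants dominate when the costs are small. We show that every switch has this defect. Near a switch the relevant boundaries must be affine. This lets us move to another switch, of essentially the same size, at which the costs of $b$ are smaller by a fixed amount. Repeating the step makes a cost negative, which is impossible.

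\section{Preliminaries}

We assume $n\ge2$. An instance is a nonnegative $n\times m$ matrix $t$ with rows $t_i$, and $t_i(S)=\sum_{j\in S}t_i^j$. A player's utility is its payment minus the cost of its bundle. A mechanism is truthful if reporting $t_i$ is a dominant strategy. It has ratio $\rho$ if its makespan is always at most $\rho$ times the optimum.

Fix $t_{-i}$. Truthfulness makes the payment to $i$ a function $p(S)$ of its bundle, and $i$ receives a bundle that maximizes $p(S)-t_i(S)$. Here $p(S)=-\infty$ for bundles that $i$ never receives. The received bundle is still a maximizer if we replace $p(S)$ by $\max_{S'\subseteq S}p(S')$. When the ratio is finite, $i$ gets nothing at high enough costs, so the new function is finite and nondecreasing. We call it the \emph{menu} of $i$.

We want to allow infinite costs and to avoid ties. Suppose that a countable dense set $X_i^j\subset(0,\infty)$ is given for each entry, and call its elements \emph{ordinary}. Consider the instances in which every entry is ordinary, $0$, or $\infty$, and every column has a finite entry. A job is a \emph{dummy} for $i$ if all other players have cost $\infty$ for it. A bundle is \emph{feasible} for $i$ if it has finite cost and contains all dummies of $i$. An allocation rule on these instances is \emph{generic} if for every $i$ and $t_{-i}$ there is a real nondecreasing menu $p$, defined on the bundles that contain all dummies of $i$, such that for every $t_i$:
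\begin{enumerate}
\item[(G1)] player $i$ gets a feasible bundle of maximum utility $p(S)-t_i(S)$;
\item[(G2)] two feasible bundles that differ in a job of positive cost have different utilities.
\end{enumerate}
The next lemma plays the role of the continuity requirement of \cite{CKK23}.

\begin{lemma}\label{lem:generic}
If there is a truthful mechanism with finite ratio $\rho$, then for suitable sets $X_i^j$ there is a generic rule with ratio $\rho$.
\end{lemma}

\begin{proof}
Enumerate as $\tau^{(1)},\tau^{(2)},\dots$ the matrices over $\mathbb Q_{\ge0}\cup\{\infty\}$ with a finite entry in each column. For $N\in\mathbb N$ and $\eta\in[1,2]^{n\times m}$, let $\tau[N,\eta]$ be obtained from $\tau$ by multiplying each finite $\tau_i^j$ by $\eta_i^j$ and replacing $\infty$ by $N$.

Draw the entries of $\eta$ independently and uniformly from $\{1+k/K:0\le k<K\}$. Consider two bundles that differ in a job $j$ with $0<\tau_i^j<\infty$. The menu of $i$ does not depend on $\eta_i^j$. Hence their utilities at $\tau[N,\eta]$ are within $\mu$ of each other with probability at most $2\mu/\tau_i^j+1/K$. For $\tau^{(r)}$ choose $\mu_r>0$ so that the terms $2\mu_r/\tau_i^j$, summed over all players and all such pairs of bundles, total at most $2^{-r-1}$. Given $N$, take $K$ large. A union bound gives a matrix $\eta^{(N)}$ for which all these utility differences exceed $\mu_r$ in absolute value at $\tau^{(r)}[N,\eta^{(N)}]$, for every $r\le N$.

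Normalize all menus by $p([m])=0$. If $S$ contains the dummies of $i$ in $\tau$, then $p(S)$ stays bounded as $N$ grows. To see this, let $i$ report $0$ on $S$ and $\Lambda$ elsewhere. The optimum is bounded independently of $N$ and $\Lambda$. So for a large constant $\Lambda$ the player receives a subset of $S$, and therefore $p(S)\ge-m\Lambda$.

By a diagonal argument, there is a subsequence along which $\eta^{(N)}$ tends to some $\eta$, and the allocation and these prices converge for every $\tau^{(r)}$. Put $X_i^j=\eta_i^j\mathbb Q_{>0}$. For large $N$ the ratio forbids the use of an entry that replaced $\infty$. Thus the limit satisfies (G1) and has ratio $\rho$. The margins $\mu_r$ give (G2).
\end{proof}

We may \emph{freeze} some jobs by fixing their columns. The rule induced on the other jobs is generic: the new price of a bundle is the best utility obtained by adding frozen jobs to it, before paying for the bundle itself. If every frozen column contains a zero, then the induced rule also inherits the ratio.

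The following two lemmas are standard.

\begin{lemma}\label{lem:mon}
In a generic rule, neither of the following changes affects whether player $i$ gets a job whose new cost for $i$ is positive:
\begin{enumerate}
\item lowering costs of $i$ for jobs it gets, raising its costs for jobs it does not get, and changing its costs for its dummies;
\item perturbing the ordinary costs of $i$ by sufficiently small amounts.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case the old bundle remains a maximizer, and (G2) applies. In the second, the finitely many strict inequalities given by (G2) persist.
\end{proof}

Consider a player with two jobs $a,b$, neither a dummy. When its cost for $b$ is $\infty$ or $0$, it gets $a$ exactly below the respective thresholds
\[
\alpha^\infty=p(a)-p(\emptyset),\qquad \alpha^0=p(ab)-p(b).
\]
Define $\beta^\infty,\beta^0$ for $b$ in the same way. All four numbers are nonnegative, and $\alpha^0-\alpha^\infty=\beta^0-\beta^\infty$.

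\begin{lemma}\label{lem:two}
Let the player have an ordinary cost $x$ for $a$ and a positive cost $y$ for $b$.
\begin{enumerate}
\item If $x$ is below both $\alpha^\infty$ and $\alpha^0$, it gets $a$. If $x$ is above both, it does not.
\item If $\alpha^\infty<x<\alpha^0$, it gets both jobs when $x+y<p(ab)-p(\emptyset)$, and nothing otherwise. The critical value of $y$ lies in $(\beta^\infty,\beta^0)$.
\item If $\alpha^0<x<\alpha^\infty$, it gets $\{a\}$ when $x-y<p(a)-p(b)$, and $\{b\}$ otherwise. The critical value of $y$ lies in $(\beta^0,\beta^\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The player prefers $\{a\}$ to $\emptyset$ iff $x<\alpha^\infty$, and $\{a,b\}$ to $\{b\}$ iff $x<\alpha^0$. In each case this eliminates two bundles. The critical value is $\beta^\infty+\alpha^0-x$ in the second case and $\beta^0+x-\alpha^0$ in the third.
\end{proof}

\section{A Lower Bound of $\min\{n,(m+1)/2\}$}\label{sec:main}

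\begin{theorem}\label{thm:main}
Every deterministic truthful mechanism for $n$ machines and $m$ jobs has ratio at least $\min\{n,(m+1)/2\}$.
\end{theorem}

The theorem rests on the following structural statement.

\begin{proposition}\label{prop:add}
Consider a generic rule with finite ratio. Suppose that every column of $t_{-i}$ has at most one finite entry, and that these entries are ordinary. Then the menu of $i$ is additive: for every non-dummy job $a$, the difference $p(S\cup\{a\})-p(S)$ is the same for all $S\not\ni a$. Thus, at an ordinary cost $t_i^a$, whether $i$ gets $a$ does not depend on its other costs.
\end{proposition}

Section~\ref{sec:prep} studies three players and two jobs. Section~\ref{sec:proof} proves the proposition and the theorem.

\subsection{Preparations for the Proof}\label{sec:prep}

Fix a generic rule for players $0,1,2$ and jobs $a,b$. The rows of an instance are these players and its columns are these jobs:
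\[
\begin{pmatrix}x&y\\u&v\\w&z\end{pmatrix}.
\]
We write $\oc{ik}$ for the outcome that gives $a$ to $i$ and $b$ to $k$. Every definition and lemma below also applies after any relabeling of the players and the jobs.

We assume that the rule is \emph{consistent}: if $w=\infty$ and $x,u,z$ are ordinary, then the winner of $a$ is the same in all instances in which exactly one of $y,v$ is zero. We call this player the \emph{plain winner}. Consistency is a weak relative of the zero-type irrelevance of \cite{ACKKS}. It will be verified in Section~\ref{sec:second}. Until then we make no use of the ratio.

\subsubsection{Stars and Switches}

An ordinary triple $(x,u;z)$ is a \emph{switch} if the plain winner is player $0$, but player $1$ gets $a$ when $y=v=w=\infty$. We will use it together with three relabeled versions:
\begin{center}
\begin{tabular}{c|c|c|c}
switch&contested job&plain winner&other contestant\\\hline
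$(x,u;z)$&$a$&0&1\\
$(y,z;u)$&$b$&0&2\\
$(z,v;x)$&$b$&2&1\\
$(w,x;v)$&$a$&2&0
\end{tabular}
\end{center}

A \emph{star} consists of a root and two leaves. Each leaf has an ordinary cost for one job and cost $\infty$ for the other, and the two leaves have different jobs. A star determines the menu of its root. It is \emph{positive} if $\alpha^0>\alpha^\infty$ and \emph{negative} if $\alpha^0<\alpha^\infty$. In both cases its \emph{$a$-window} is the open interval between $\alpha^0$ and $\alpha^\infty$, and its \emph{$b$-window} is defined likewise. Its \emph{boundary function}, a function of the costs of the leaves, is $p(ab)-p(\emptyset)$ if it is positive and $p(a)-p(b)$ if it is negative. We name five stars after their boundary functions:
\begin{center}
\begin{tabular}{c|c|c|c}
star&root&sign considered&boundary in Lemma~\ref{lem:two}\\\hline
$\St_C(u,z)$&0&positive&$x+y=C(u,z)$\\
$\St_D(x,z)$&1&negative&$u-v=D(x,z)$\\
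$\St_E(u,y)$&2&negative&$w-z=E(u,y)$\\
$\St_G(x,v)$&2&positive&$w+z=G(x,v)$\\
$\St_K(w,v)$&0&negative&$x-y=K(w,v)$
\end{tabular}
\end{center}
By consistency, the following statements are equivalent:
\begin{itemize}
\item $(x,u;z)$ is a switch;
\item $\St_C(u,z)$ is positive and $x$ is in its $a$-window;
\item $\St_D(x,z)$ is negative and $u$ is in its $a$-window.
\end{itemize}
So every switch joins a positive star to a negative star. In the same way $(y,z;u)$ joins $\St_C$ to $\St_E$, $(z,v;x)$ joins $\St_G$ to $\St_D$, and $(w,x;v)$ joins $\St_G$ to $\St_K$.

\begin{example}\label{ex:cyclic}
Minimize the total cost, after subtracting $\gamma>0$ from the outcomes $\oc{01},\oc{12},\oc{20}$ and adding $\gamma$ to $\oc{10},\oc{21},\oc{02}$. When the costs are large compared with $\gamma$, the five stars have the signs in the table, all windows have length $3\gamma$, and
\[
C=u+z-\gamma,\quad D=x-z,\quad E=u-y,\quad G=x+v-\gamma,\quad K=w-v .
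\]
Consistency fails at small costs.
\end{example}

The \emph{corner} of a switch $(x,u;z)$ is the pair
\[
y^*=C(u,z)-x,\qquad v^*=u-D(x,z).
\]
By Lemma~\ref{lem:two}, $y^*$ and $v^*$ lie in the $b$-windows of the two stars. In particular they are positive.

\begin{lemma}\label{lem:corner}
Let $(x,u;z)$ be a switch, $w=\infty$, and $y,v>0$. The outcome is $\oc{12}$ if $y>y^*$ and $v>v^*$. It is $\oc{01}$ if $y>y^*$ and $v<v^*$. It is $\oc{00}$ if $y<y^*$ and $v>v^*$.
\end{lemma}

\begin{proof}
Fix $y>y^*$. Player $1$ gets $a$ at $v=\infty$ but not at $v=0$. By Lemma~\ref{lem:two}(3) it gets exactly one job for every $v>0$. Similarly, fix $v>v^*$. Player $0$ gets $a$ at $y=0$ but not at $y=\infty$, so it gets both jobs or none for every $y>0$.

If $y>y^*$ and $v>v^*$, these two facts leave only $\oc{12}$. If $v<v^*$, then player $0$ gets $a$ at $y=0$ and at $y=\infty$, hence at every $y$. For $y>y^*$ this gives $\oc{01}$. If $y<y^*$, then player $0$ gets $a$ at $v=0$ and at $v=\infty$, hence at every $v$. For $v>v^*$ this gives $\oc{00}$.
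\end{proof}

We record the cases of the lemma that we will need for the four switches.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|l}
\text{switch}&\text{infinite cost}&\text{condition}&\text{outcome}\\\hline
(x,u;z)&w&x+y>C&\oc{12}\text{ if }u-v<D,\ \text{else }\oc{01}\\
(y,z;u)&v&x+y>C&\oc{12}\text{ if }w-z>E,\ \text{else }\oc{20}\\
(z,v;x)&y&u-v>D&\oc{01}\text{ if }w+z>G,\ \text{else }\oc{22}\\
(w,x;v)&u&w+z>G&\oc{01}\text{ if }x-y<K,\ \text{else }\oc{20}
\end{array}
\end{equation}

\begin{lemma}\label{lem:open}
Every ordinary triple sufficiently close to a switch $(x,u;z)$ is a switch.
\end{lemma}

\begin{proof}
First vary $z$ alone. Take ordinary $y_1<y^*<y_2$ in the $b$-window of $\St_C(u,z)$. When the root of this star reports $(0,y_2)$, $(\infty,y_1)$, $(x,y_1)$, $(x,y_2)$, job $b$ goes to players $0,2,0,2$ respectively. By Lemma~\ref{lem:mon}(2) for player $2$, this remains true after a small change of $z$. The first two reports show that the new star is positive and has $y_1,y_2$ in its $b$-window. The last two show that $C-y_2<x<C-y_1$. Hence $x$ is in its $a$-window.

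Now take ordinary $u_1<u<u_2$ in the $a$-window of $\St_D(x,z)$. Then take ordinary $x_1<x<x_2$ in the $a$-windows of both $\St_C(u_1,z)$ and $\St_C(u_2,z)$. The four triples $(x_k,u_l;z)$ are switches, and they remain so after a small change of $z$. Since windows are intervals, the same holds for the whole rectangle.
\end{proof}

\subsubsection{The Boundaries Are Affine}

In the two-player characterizations \cite{DS08,CKV08}, affine boundaries come from comparing the menus of the two players. Here the third player could take $b$ and spoil the comparison. The next lemma prevents this.

\begin{lemma}\label{lem:out}
Let $(z,v;x)$ be a switch. If $u=w=\infty$ and $y>0$, then player $2$ does not get $b$.
\end{lemma}

\begin{proof}
Keep $u=\infty$, and let $p$ be the menu of player $2$, with $p(\emptyset)=0$. Let $f$ be the upper end of the $a$-window of $\St_G(x,v)$. This window contains $G-z$.

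For ordinary $w>f$, the plain winner of $a$ is player $0$. So if the cost of player $2$ for $b$ is $\infty$, then player $0$ gets $a$ both at $y=0$ and at $y=\infty$, and hence at the given $y$. This shows that $p(a)\le f$.

For ordinary $w\in(G-z,f)$ the triple $(w,x;v)$ is a switch. By \eqref{eq:table}, player $2$ gets $\emptyset$ or $\{a\}$. Thus $p(b)-z\le\max\{0,p(a)-w\}\le f-w$. Letting $w$ tend to $f$ gives $p(b)\le z$, and (G2) makes the inequality strict.
\end{proof}

\begin{lemma}\label{lem:affine}
Let $(x,u;z)$ be a switch. Then $C(\cdot,z)$ is affine on the $a$-window of $\St_D(x,z)$, and $D(\cdot,z)$ is affine on the $a$-window of $\St_C(u,z)$. The two slopes are positive and their product is $1$.
\end{lemma}

\begin{proof}
We first show that the corners of any two switches $(x_1,u_1;z)$ and $(x_2,u_2;z)$ satisfy
\begin{equation}\label{eq:order}
(v_2^*-v_1^*)(y_2^*-y_1^*)\ge0 .
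\end{equation}
Suppose instead that $y_1^*<y_2^*$ and $v_2^*<v_1^*$. Choose ordinary $y\in(y_1^*,y_2^*)$ and $v\in(v_2^*,v_1^*)$, with $v$ so close to $v_2^*$ that $(z,v;x_2)$ is a switch. With $w=\infty$, Lemma~\ref{lem:corner} gives the outcome $\oc{01}$ at $(x_1,u_1)$ and $\oc{00}$ at $(x_2,u_2)$.

Raise $u$ to $\infty$ in both instances. Player $1$ keeps its bundle. In the second instance player $2$ does not get $b$, by Lemma~\ref{lem:out}. So player $0$ gets $b$ at $x_2$ but not at $x_1$. This contradicts Lemma~\ref{lem:mon}(1), since $a$ is now a dummy for player $0$. This proves \eqref{eq:order}.

We suppress $z$ from the notation. Let $I$ be a closed interval with ordinary endpoints in the $a$-window of $\St_D(x)$. For ordinary $x'>x$ close to $x$, the interval $I$ also lies in the $a$-window of $\St_D(x')$. Put $\delta=x'-x$ and $d=D(x')-D(x)$. For ordinary $u_1,u_2\in I$, \eqref{eq:order} gives
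\begin{equation}\label{eq:step}
(u_2-u_1-d)\bigl(C(u_2)-C(u_1)-\delta\bigr)\ge0 .
\end{equation}
Taking $u_1=u_2$ shows that $d\ge0$. If $d=0$, then $C$ grows by at least $\delta$ between any two ordinary points of $I$, which is impossible. So $d>0$. Also, $C$ is nondecreasing on $I$, by \eqref{eq:order} with $x_1=x_2=x$.

By \eqref{eq:step}, $C$ grows by at most $\delta$ over a step shorter than $d$, and by at least $\delta$ over a step longer than $d$. Subdividing $[u_1,u_2]$ in these two ways gives
\[
\Bigl|C(u_2)-C(u_1)-\frac\delta d\,(u_2-u_1)\Bigr|\le\delta .
\]
Let $x'$ decrease to $x$. It follows that $C$ is affine on $I$, with slope $\lim\delta/d$.

Inequality \eqref{eq:order} is unchanged when $(x,D)$ is exchanged with $(u,C)$. The same argument therefore shows that $C(u')>C(u)$ for $u'$ slightly above $u$, and that $D$ is affine with slope $\lim\,(u'-u)/(C(u')-C(u))$.
\end{proof}

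Every positive or negative star belongs to switches for both jobs. By Lemmas~\ref{lem:open} and~\ref{lem:affine}, nearby stars have the same sign, and the boundary function is locally affine in each variable separately. It therefore agrees locally with a polynomial, which we also evaluate at non-ordinary points. Writing partial derivatives as subscripts, at switches $(x,u;z)$ and $(y,z;u)$ we have
\begin{equation}\label{eq:signs}
C_u,\,C_z,\,D_x,\,E_u>0,\qquad D_z,\,E_y<0,\qquad C_uD_x=1,\qquad C_zE_y=-1 .
\end{equation}

\subsubsection{From One Switch to the Next}

\begin{lemma}\label{lem:next}
Let $(\bar x,\bar u;\bar z)$ be a switch with corner $(y^*,v^*)$. Let $\bar y>y^*$ be an ordinary point of the $b$-window of $\St_C(\bar u,\bar z)$. Put $\bar v=v^*$ and $\bar w=\bar z+E(\bar u,\bar y)$. Then $G$ agrees with a polynomial near $(\bar x,\bar v)$, and:
\begin{enumerate}
\item $\bar w+\bar z>G(\bar x,\bar v)$;
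\item every ordinary triple $(w,x;v)$ near $(\bar w,\bar x;\bar v)$ is a switch;
\item $K$ agrees with a smooth function near $(\bar w,\bar v)$, and near $(\bar x,\bar y,\bar u,\bar z)$,
\begin{equation}\label{eq:K}
K\bigl(z+E(u,y),\,u-D(x,z)\bigr)=x-y .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\bar w$ is positive, since it lies in the $a$-window of $\St_E(\bar u,\bar y)$. Take ordinary $v_1<\bar v<v_2$ in the $b$-window of $\St_D(\bar x,\bar z)$. By Lemma~\ref{lem:open}, $(z,v;x)$ is a switch for all ordinary $(x,z)$ near $(\bar x,\bar z)$ and all ordinary $v\in[v_1,v_2]$. By Lemma~\ref{lem:affine}, $G(x,\cdot)$ is affine on $[v_1,v_2]$, and $G(\cdot,v_1)$ and $G(\cdot,v_2)$ are affine near $\bar x$. So $G$ is a polynomial near $(\bar x,\bar v)$.

We restrict $(x,y,u,v,z)$ to a small neighborhood of $(\bar x,\bar y,\bar u,\bar v,\bar z)$, and allow any $w>0$. At the ordinary points of this region, $(x,u;z)$, $(y,z;u)$ and $(z,v;x)$ are switches, and $x+y>C(u,z)$. Define
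\[
\varphi=u-v-D(x,z),\qquad \psi=w-z-E(u,y),\qquad \chi=w+z-G(x,v).
\]
By (G2), none of these functions vanishes at an ordinary point. At $\bar t=(\bar x,\bar y,\bar u,\bar v,\bar w,\bar z)$ we have $\varphi=\psi=0$.

Say that a player \emph{wants} a job if it prefers that job alone to the empty bundle. This does not depend on its cost for the other job. The first three rows of \eqref{eq:table} give:
\begin{enumerate}
\item[(W1)] player $2$ wants $b$ iff $\varphi<0$;
\item[(W2)] player $1$ wants $a$ iff $\psi>0$;
\item[(W3)] when $\varphi>0$, player $0$ wants $a$ iff $\chi>0$.
\end{enumerate}

\begin{claim}\label{cl:facet}
Let $t^*$ be a real point of the region with $\varphi=0$, $\psi>0$ and $\chi\ge0$. At ordinary points near $t^*$, the outcome is $\oc{12}$ if $\varphi<0$ and $\oc{01}$ if $\varphi>0$.
\end{claim}

To prove the claim, recall that $D_z<0$. So there is an ordinary $z'$ such that replacing $z$ by $z'$ makes $\varphi,\psi,\chi$ all positive, throughout a neighborhood $U$ of $t^*$. After this replacement players $0$ and $1$ both want $a$. They get one job each, and player $2$ gets nothing. Hence player $2$ does not want $a$. This conclusion does not depend on $z$, so it holds at all ordinary points of $U$. Shrink $U$ so that $\psi>0$ on it. Then player $1$ gets at least one job.

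If $\varphi<0$, player $2$ also gets a job, and that job cannot be $a$. The outcome is $\oc{12}$. If $\varphi>0$, player $2$ wants neither job, so the outcome is $\oc{01}$, $\oc{10}$ or $\oc{11}$. From a point close enough to $t^*$ we can reach $\varphi<0$ within $U$ by raising $x$ alone, and also by lowering $u$ alone. Both moves lead to $\oc{12}$. By Lemma~\ref{lem:mon}(1), the first move excludes $\oc{10}$ and the second excludes $\oc{11}$. This proves the claim.

\medskip\noindent\emph{Part 1.}
Suppose that $\chi(\bar t)<0$. Raise $w$ until $\chi=0$. The resulting point satisfies the hypothesis of the claim. Near it there are ordinary points with $\varphi>0$ and $\chi<0$, and their outcome is $\oc{01}$. This contradicts (W3). Thus $\chi(\bar t)\ge0$ for every admissible $\bar y$. By Lemma~\ref{lem:affine}, $\bar w$ is strictly decreasing in $\bar y$, while $G(\bar x,\bar v)$ does not depend on $\bar y$. Comparing with a larger $\bar y$ makes the inequality strict.

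\medskip\noindent\emph{The menu of player 1.}
Let $\hat u(y,w,z)$ be the solution $u$ of $\psi=0$ near $\bar u$. It is smooth and increasing in $w$. Fix ordinary $(x,y,w,z)$ near $(\bar x,\bar y,\bar w,\bar z)$, and let $p$ be the menu of player $1$. By (W2), $p(a)-p(\emptyset)=\hat u$.

Take an ordinary $u$ slightly below $\hat u$. By Part 1, the claim applies at $v=u-D(x,z)$. So the bundle of player $1$ changes from $\{b\}$ to $\{a\}$ at this value of $v$, and $p(a)-p(b)=D(x,z)$. Subtracting the two equations, we find that when $u=\infty$,
\begin{equation}\label{eq:price}
\text{player $1$ gets $b$}\iff v<\hat u(y,w,z)-D(x,z).
\end{equation}

\noindent\emph{Part 2.}
Let $f(x,v)$ be the upper end of the $a$-window of $\St_G(x,v)$. Set $u=\infty$, $y=\bar y$, $z=\bar z$. Fix an ordinary $x^-$ slightly below $\bar x$. For every ordinary $w<\bar w$ close enough to $\bar w$,
\[
\hat u(\bar y,w,\bar z)-D(\bar x,\bar z)<\bar v<\hat u(\bar y,w,\bar z)-D(x^-,\bar z).
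\]
Fix such a $w$, and take ordinary $(x,v)$ near $(\bar x,\bar v)$. By \eqref{eq:price}, player $1$ gets $b$ at $x^-$ but not at $x$.

Suppose that $w>f(x,v)$. As in the proof of Lemma~\ref{lem:out}, player $2$ does not get $a$ when its cost for $b$ is $\infty$. It also does not get $a$ when that cost is $0$, since the plain winner is player $0$. By Lemma~\ref{lem:two}(1) it does not get $a$ at $\bar z$. By Lemmas~\ref{lem:mon} and~\ref{lem:out} it does not get $b$ either. So player $0$ gets both jobs at $x$, and it keeps both at $x^-$. This is a contradiction.

Hence $f(x,v)\ge w$ near $(\bar x,\bar v)$. Apply this with a slightly smaller $\bar y$, which gives a larger $\bar w$. We find that $f(x,v)$ exceeds the original $\bar w$ by a fixed positive amount near $(\bar x,\bar v)$. The window also contains $G(x,v)-\bar z$, which by Part 1 is below $\bar w$ by a fixed positive amount. So the window contains a fixed neighborhood of $\bar w$, as required.

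\medskip\noindent\emph{Part 3.}
By Parts 1 and 2, the last row of \eqref{eq:table} applies near $(\bar x,\bar y,\bar v,\bar w,\bar z)$. It says that when $u=\infty$, player $1$ gets $b$ iff $x<y+K(w,v)$. Compare this with \eqref{eq:price}. At ordinary points, $y+K(w,v)$ equals the solution $x$ of $v=\hat u(y,w,z)-D(x,z)$. This solution is a smooth function of $(y,v,w,z)$ because $D_x>0$. By density, $K$ extends smoothly and satisfies \eqref{eq:K}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The proof has three parts. We show that there are no switches, deduce Proposition~\ref{prop:add}, and then carry out the averaging argument of the warm-up.

\subsubsection{First Part: There Are No Switches}

\begin{proposition}\label{prop:none}
A consistent generic rule for three players and two jobs has no switch. Thus $\alpha^0=\alpha^\infty$ in every star.
\end{proposition}

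\begin{proof}
To a positive or negative star assign a vector of \emph{weights}, defined up to a common factor. The root has weight $1$. The weight of a leaf is the absolute value of the derivative of the boundary function with respect to that leaf's cost. In the order of the players $0,1,2$, the star $\St_C$ has weights $(1,C_u,C_z)$ and the star $\St_D$ has weights $(D_x,1,-D_z)$.

The two stars of a switch have the same weights. Indeed, differentiating \eqref{eq:K} in $x$, $y$ and $z$ gives
\[
K_vD_x=-1,\qquad K_wE_y=-1,\qquad K_w=K_vD_z .
\]
Together with \eqref{eq:signs}, this yields $D_z=D_x/E_y=-D_xC_z$. Therefore $(D_x,1,-D_z)=D_x\cdot(1,C_u,C_z)$.

Suppose that a switch exists. Multiply each player's costs and prices by its weight. The rule remains generic and consistent. The switch now has equal weights, and so does every star connected to it by a chain of switches.

For a switch $\sigma=(x,u;z)$, let $\beta^0$ be the upper end of the $b$-window of $\St_C(u,z)$. Define the \emph{depth} and the \emph{height} of $\sigma$ by
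\[
d(\sigma)=\beta^0-y^*,\qquad h(\sigma)=y^*+v^*+z .
\]
Both are positive. We claim that for every switch $\sigma$ with equal weights and every $\varepsilon>0$, there is a switch $\sigma'$ with equal weights such that
\begin{equation}\label{eq:descent}
d(\sigma')\ge d(\sigma)-\varepsilon,\qquad h(\sigma')\le h(\sigma)-d(\sigma)+\varepsilon .
\end{equation}

Apply Lemma~\ref{lem:next} to $\sigma=(\bar x,\bar u;\bar z)$, with $\bar y$ slightly above $y^*$. Since the weights are equal, $E(\bar u,\cdot)$ has slope $-1$ on the whole $b$-window of $\St_C(\bar u,\bar z)$. Use Part 1 of the lemma with points of this window that tend to $\beta^0$ in place of $\bar y$. This gives
\begin{equation}\label{eq:drop}
G(\bar x,\bar v)-\bar w\le\bar z-(\beta^0-\bar y).
\end{equation}

Let $\sigma'=(w,\bar x;v)$ for ordinary $(w,v)$ near $(\bar w,\bar v)$. By Part 2 of the lemma it is a switch. It has equal weights, since the switch $(\bar z,v;\bar x)$ joins its star $\St_G(\bar x,v)$ to $\St_D(\bar x,\bar z)$. Its corner consists of
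\[
z'=G(\bar x,v)-w\qquad\text{and}\qquad y'=\bar x-K(w,v).
\]
As $(w,v)$ tends to $(\bar w,\bar v)$, we have $v\to v^*$, and $y'\to\bar y$ by \eqref{eq:K}. The limit of $z'$ is bounded by \eqref{eq:drop}. Now $h(\sigma')=z'+y'+v$. Also $d(\sigma')>\bar z-z'$, because $\bar z$ lies in the $b$-window of $\St_G(\bar x,v)$. So \eqref{eq:descent} holds when $\bar y$ is close to $y^*$ and $(w,v)$ is close to $(\bar w,\bar v)$.

Start from a switch of depth $d_0$, and apply \eqref{eq:descent} repeatedly with $\varepsilon=d_0/4,\,d_0/8,\dots$, relabeling the players each time. The depth never falls below $d_0/2$, so the height drops by at least $d_0/4$ at each step. But heights are positive, a contradiction.
\end{proof}

\subsubsection{Second Part: Proposition~\ref{prop:add}}\label{sec:second}

We first show that a finite ratio implies consistency.

\begin{lemma}\label{lem:consistent}
Consider a generic rule with finite ratio for two jobs and any number of players. Let players $0$ and $1$ have ordinary costs $x,u$ for $a$, and costs $y,v$ for $b$. Let every other player have cost $\infty$ for $a$ and a fixed positive cost, possibly $\infty$, for $b$. Then the winner of $a$ is the same whenever exactly one of $y,v$ is zero.
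\end{lemma}

\begin{proof}
Let $y=0$ and $v>0$. We claim that player $1$ does not get $b$. If it gets both jobs, lower $u$ to $0$. It keeps $b$, although the optimum is now $0$, which is impossible. If it gets only $b$, then player $0$ gets $\{a\}$, so the menu of player $0$ has $p(a)=p(ab)$. At $x=0$ and any $y>0$, player $0$ then refuses $b$. The makespan is bounded away from zero while the optimum is at most $y$, which is again impossible.

So at $y=0$ player $1$ chooses between $\emptyset$ and $\{a\}$, and the winner $W$ of $a$ does not depend on $v>0$. This holds for every ordinary $x$. Hence the threshold of player $0$ for $a$ at $y=0$ does not depend on $v$, and by (G2) it differs from $x$. Raising the cost of $b$ from $0$ to $y$ moves this threshold by at most $y$. Thus $W$ wins $a$ for all small $y$ and all $v>0$.

Symmetrically, there is a player who wins $a$ for all small $v$, including $v=0$, and all $y>0$. Taking both $y$ and $v$ small and positive shows that this player is $W$.
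\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:add}]
We use induction on $m$, simultaneously for all generic rules with finite ratio and all players. The case $m=1$ is trivial. If $i$ has a dummy, freeze it with cost $0$ for $i$ and apply the induction hypothesis. So assume that $m\ge2$ and that $i$ has no dummy.

Freeze any job $b$ with $t_i^b=0$. By induction, $p(S\cup\{a\})-p(S)$ is the same for all $S$ that contain $b$ but not $a$. Two nonempty sets can be compared through their union. Hence this difference has one value $\theta_a$ for all nonempty $S\not\ni a$.

It remains to show that $p(a)-p(\emptyset)=\theta_a$ for all $a$. Fix $a$ and another job $b$. Freeze every other job $c$ with $t_i^c=\infty$, so that each frozen column has exactly one finite entry. The induced menu of $i$ on $\{a,b\}$ is the restriction of $p$.

The induced rule need not have finite ratio. We claim that it nevertheless satisfies the conclusion of Lemma~\ref{lem:consistent}, under any labeling. Suppose that players $k$ and $l$ alone compete for $a$, and that exactly one of them has cost $0$ for $b$. Freeze only $b$. Its column contains a zero, so the induction hypothesis applies to player $k$ on the other $m-1$ jobs. It shows that the winner of $a$ does not change if we set $t_k^c=0$ for all $c\ne a,b$. After this change every column other than $a$ and $b$ contains a zero, and Lemma~\ref{lem:consistent} applies. This proves the claim.

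Suppose that the competitors of $i$ for $a$ and $b$ are different players. Give all the remaining players cost $\infty$ for both jobs. We obtain a consistent rule for three players, and Proposition~\ref{prop:none} gives $\alpha^\infty=\alpha^0$ for player $i$.

Suppose instead that one player $k$ competes with $i$ for both jobs. When $t_i^b=\infty$, job $b$ is a dummy for $k$, so lowering $t_k^b$ to $0$ does not change the winner of $a$. By the claim, this is also the winner when $t_i^b=0$ and $t_k^b$ has its original value. Again $\alpha^\infty=\alpha^0$.

In both cases $p(a)-p(\emptyset)=\alpha^\infty=\alpha^0=\theta_a$.
\end{proof}

\subsubsection{Third Part: Concluding the Proof}

Consider a generic rule with finite ratio $\rho$, and let $m\ge2$. Reserve one job $d$ as the dummy of a root. Divide the other jobs among at most $n-1$ leaves, with one or two jobs for each leaf. Assign the roles of root and leaves to distinct players uniformly at random.

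Fix $q\in\mathbb N$. Each leaf independently draws a uniform $r\in[q]$. Its first job has \emph{level} $r$, and its second job, if there is one, has level $q+1-r$. Thus the level of every job is uniform on $[q]$. Let $R$ be the largest sum of levels at a leaf.

\begin{lemma}\label{lem:average}
$\displaystyle\rho\ge1+\frac{(m-1)q}{2\,\E[R]}$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and ordinary costs $\tau_i^j(r)\in(r,r+\varepsilon)$ for all $i,j,r$. A leaf reports the costs given by its levels on its own jobs, and $\infty$ elsewhere. Players without a role report $\infty$ on every job. For $j\ne d$, let $N_j$ be the number of levels $r\in[q]$ such that the root $i$ gets $j$ at cost $\tau_i^j(r)$. By Proposition~\ref{prop:add}, this does not depend on the root's other costs.

We claim that $\E[N_j]=q/2$. Condition on the players and levels of all leaves except the leaf of $j$. Let players $i$ and $k$ fill the roles of the root and of this leaf, in some order, and give them levels $r$ and $r'$ for $j$. Build an instance $T$ in which each of $i,k$ reports as it would in the role of this leaf with its own level, except that both have an ordinary cost for $d$.

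In $T$, Proposition~\ref{prop:add} applies to both $i$ and $k$. So raising $t_k^d$ to $\infty$ does not change the winner of $j$, and neither does raising $t_i^d$ to $\infty$. The first change produces our instance with root $i$, and the second produces it with root $k$. Therefore $i$, as a root at level $r$, beats the leaf $k$ at level $r'$ exactly when $k$, as a root at level $r'$, loses to the leaf $i$ at level $r$. These two situations are equally likely. Hence a root at a uniform level wins $j$ with probability $1/2$, which proves the claim.

Now let the root report $\tau_i^j(N_j)$ for each $j\ne d$, or $0$ if $N_j=0$. Let it report an ordinary cost in $(R,R+\varepsilon)$ for $d$. By Proposition~\ref{prop:add} it gets every job with $N_j>0$, so its load is at least $R+\sum_jN_j$. Giving each leaf its own jobs shows that the optimum is at most $R+2\varepsilon$. Taking expectations,
\[
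\rho\,(\E[R]+2\varepsilon)\ge\E[R]+(m-1)q/2 .
\]
Let $\varepsilon$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $m\ge2$ and that the ratio $\rho$ is finite. Pass to a generic rule by Lemma~\ref{lem:generic}. If $m>2n-1$, freeze the surplus jobs at cost $0$. So we may assume that $m\le2n-1$, and then the $m-1$ jobs can be divided among the leaves as above. Since $R\le q+1$, Lemma~\ref{lem:average} with $q\to\infty$ gives $\rho\ge1+(m-1)/2$.
\end{proof}

\section{Lower Bounds for Small Instances}\label{sec:small}

When there are enough machines, it is slightly better to give each leaf a single job.

\begin{theorem}\label{thm:small}
If $2\le m\le n$, then $\rho(n,m)\ge m/2+1$.
\end{theorem}

\begin{proof}
Pass to a generic rule and use $m-1$ leaves with one job each. Then $R$ is the maximum of $m-1$ independent uniform levels, so $\E[R]/q\to(m-1)/m$ as $q\to\infty$. Apply Lemma~\ref{lem:average}.
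\end{proof}

The table compares Theorems~\ref{thm:main} and~\ref{thm:small} with the bounds stated in earlier work for the same numbers of machines and jobs.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$(n,m)$&$(3,3)$&$(3,4)$&$(3,5)$&$(10,21)$\\\hline
earlier bound&$2.2055$ \cite{DS20}&$1+\sqrt2$ \cite{DS20}&$1+\sqrt2$ \cite{CKV07}&$2.873$ \cite{DS20}\\
new bound&$2.5$&$2.5$&$3$ (tight)&$10$ (tight)
\end{tabular}
\end{center}

\section{Beating VCG with Few Jobs}\label{sec:upper}

\begin{theorem}\label{thm:upper}
Let $n=24s$ and $24s\le m\le32s$, where $s\in\mathbb N$. Then $\rho(n,m)\le m-s/101$.
\end{theorem}

We have not optimized the constants. The mechanism borrows two familiar ideas. One set of bidders estimates a scale for the others, as in sampling auctions \cite{GHW}. A set of bidders that cannot win a job decides between the others, as in impartial selection \cite{HM}.

\subsection{The Mechanism}

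Split the machines into two teams of size $12s$. Split each team into groups $H_0,H_1,H_2$ of size $4s$, with indices taken modulo $3$. Ties between machines or between jobs are broken by index.

Fix a team. Let $o_j$ be the smallest cost of job $j$ in the \emph{other} team. Let $J$ consist of the $s$ jobs with the smallest $o_j$, and put
\[
\lambda=\max_{j\in J}o_j,\qquad L=1.01\lambda .
\]
A group of the team \emph{covers} a job if one of its machines has cost at most $L$ for it. Let $P$ consist of the first $2s$ jobs covered by $H_1$, or of all of them if there are fewer.

Let $\mu_j$ be the smallest cost of job $j$ over all machines. The job is handled by the team of its cheapest machine. If $j\in J$ or $\mu_j\notin[2L/3,L]$, it goes to that machine. Otherwise it goes to the cheapest machine in a group chosen by the following \emph{group rule}:
\begin{itemize}
\item if only one group covers $j$, choose that group;
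\item if exactly $H_k$ and $H_{k+1}$ cover $j$, choose $H_{k+1}$;
\item if all three cover $j$, choose $H_2$ when $j\in P$ and $H_0$ otherwise.
\end{itemize}
The winner's cost is at most $\frac32\mu_j$, and also at most $\max\{\mu_j,L\}$.

\subsection{Proof of Theorem~\ref{thm:upper}}

\subsubsection*{Truthfulness}

A machine does not influence the set $J$ or the number $L$ of its own team. Only machines in $H_1$ influence $P$, and $P$ matters only for jobs that they cannot get. So, given the other reports, whether machine $i$ gets $j$ depends only on $t_i^j$.

Suppose that $i$ gets $j$ and lowers $t_i^j$. The same team handles the job. If the group rule applies both before and after the change, the covering groups stay the same, and $i$ remains the cheapest in its group. If it applies only after the change, then $i$ is the only machine of the team with cost at most $L$. If it does not apply after the change, then $i$ is the cheapest machine. In every case $i$ keeps the job.

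Thus each job is given to $i$ below a finite threshold that is independent of $t_i$. Paying these thresholds makes the mechanism truthful.

\subsubsection*{The Ratio}

If the optimum is $0$, so is the makespan. Otherwise scale the optimum to $1$, so that $\mu_j\le1$ for all $j$. Fix an optimal schedule, and say that a machine \emph{holds} the jobs it has in that schedule. We bound the load of a machine $i$, using the parameters of its team.

\paragraph{Case 1: $L\le1$.} Every job that $i$ gets costs it at most $1$, and those in $J$ cost it at most $\lambda\le1/1.01$. The load is at most $m-s/101$.

\paragraph{Case 2: $\lambda>1$.} The other team holds only jobs in $J$, and these contribute at most $s$ to the load of $i$. The jobs held by the team of $i$ contribute at most $\frac32\cdot12s$. The load is at most $19s<m-s/101$.

\paragraph{Case 3: $1<L\le1.01$.} Let $W$ be the set of jobs that $i$ gets at cost at least $2L/3$. Each $j\in W$ has $\mu_j\ge2L/3>1/2$, so every machine holds at most one job of $W$. Each group covers the jobs it holds, and the jobs in $W\setminus J$ are assigned by the group rule. We claim that $|W|\le m-s$.
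\begin{itemize}
\item If $i\in H_1$, then no job of $W\setminus J$ is covered by $H_2$. So $H_2$ holds at most $s$ jobs of $W$, and $|W|\le21s$.
\item If $i\in H_2$, then every job of $W$ covered by $H_0$ is in $J\cup P$. So $H_0$ holds at most $3s$ jobs of $W$, and $|W|\le23s$.
\item If $i\in H_0$, then $W$ is disjoint from $P\setminus J$. If $|P|=2s$, this gives $|W|\le m-s$. Otherwise $H_1$ holds fewer than $2s$ jobs, and $|W|\le22s$.
\end{itemize}
This proves the claim. Since $m\le32s$, the load of $i$ is at most
\[
L|W|+\tfrac23L\,(m-|W|)\le1.01\,(m-s/3)\le m-s/101 ,
\]
which completes the proof of Theorem~\ref{thm:upper}.

\medskip
Adding jobs of cost $0$ shows that $\rho(n,m)$ is nondecreasing in $m$. So when $24$ divides $n$, the least $m$ with $\rho(n,m)=n$ lies between $(1+\frac1{2424})n$ and $2n-1$. We leave open its exact value, as well as the question of \cite{DS20} whether $\rho(3,3)<3$.

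\end{document}
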